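\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\unc}{\mathrm{unc}}
\newcommand{\cro}{\mathrm{cr}}
\newcommand{\lcr}{\mathrm{lcr}}
\newcommand{\uncut}{\textsc{Min UnCut}}

\title{Hardness of approximation for genus and crossing numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The genus, the crossing number and the local crossing number are three standard measures of how far a graph is from being planar. All three are NP-hard to compute. For the first two, it has been a long-standing question whether they can be approximated within a constant factor.

We show that an $\alpha$-approximation for the orientable genus of cubic graphs, or for the crossing number of general graphs, gives a $(1+\varepsilon)\alpha$-approximation for \uncut. By the recent hardness theorem for \uncut, neither parameter has a constant-factor approximation unless $\mathrm{P}=\mathrm{NP}$. For the local crossing number we obtain a polynomial gap without using any earlier inapproximability result: it is NP-hard to distinguish $1$-planar graphs on $N$ vertices from graphs that are not $N^{1/3-\varepsilon}$-planar. The proofs adapt a method that Bliznets, Cygan, Komosa and Pilipczuk developed for $H$-free edge modification.
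\end{abstract}

\section{Introduction}

A graph that is not planar can be drawn either on a more complicated surface or in the plane with crossings. The \emph{genus} $\gamma(G)$ is the least number of handles that must be added to the sphere so that $G$ embeds in it. The \emph{crossing number} $\cro(G)$ is the least number of crossings in a drawing of $G$ in the plane. The \emph{local crossing number} $\lcr(G)$ is the least $k$ such that $G$ is \emph{$k$-planar}, that is, has a drawing with at most $k$ crossings on each edge. Throughout, genus means orientable genus, and $N$ is the number of vertices of $G$.

Thomassen proved that computing the genus is NP-hard~\cite{Tho89}, also for cubic graphs~\cite{Tho97}. Chen, Kanchi and Kanevsky~\cite{CKK97} excluded an additive error of $N^{1-\varepsilon}$. On the positive side, Chekuri and Sidiropoulos~\cite{CS18} find an embedding of genus $\poly(\OPT,\log N)$ for graphs of bounded degree, and Jing and Mohar~\cite{JM18} give an approximation scheme for dense graphs. Kawarabayashi and Sidiropoulos~\cite{KS15,KS19} obtained further algorithms for the Euler genus, in which non-orientable surfaces are allowed too. This line of work left open whether a constant-factor approximation exists.

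The situation for the crossing number is similar. Garey and Johnson~\cite{GJ83} proved NP-hardness, and Cabello~\cite{Cab13} showed that approximation within \emph{some} constant $c>1$ is NP-hard. Chuzhoy and Tan~\cite{CT22} achieve the ratio $N^{o(1)}\cdot\poly(\Delta)$ for maximum degree $\Delta$. The reduction of Garey and Johnson starts from linear arrangement, so it offers a route to larger factors under the Small Set Expansion Hypothesis~\cite{RST12}. We know of no earlier result that excludes every constant factor under $\mathrm{P}\neq\mathrm{NP}$, or under the Unique Games Conjecture.

For the local crossing number, already $1$-planarity is NP-complete~\cite{GB07,KM13}. Urschel and Wellens~\cite{UW21} excluded the ratio $2-\varepsilon$. The strongest bound we know of is due to Gima, Kobayashi and Okada~\cite{GKO25}, who exclude every constant ratio.

\paragraph*{Our motivation and results.}
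Bliznets, Cygan, Komosa and Pilipczuk~\cite{BCKP16} proved that $H$-free edge deletion and completion have no $\poly(\OPT)$-approximation for most graphs $H$. They first establish hardness of a \emph{sandwich} or \emph{quarantined} problem, in which some modifications are forbidden outright, by an argument that never uses a budget. They then enforce each prohibition with so many copies of a gadget that violating it costs more than the whole approximation gap. We carry this method over to embeddings and drawings.

Our first two results relate genus and crossing number to \uncut, the problem of splitting the vertices of a graph into two parts so that few edges lie inside the parts. A recent preprint of OpenAI~\cite{OAI26} shows that \uncut{} is NP-hard to approximate within every constant (Theorem~\ref{thm:uncut} below).

\begin{theorem}\label{thm:genus}
Let $\alpha\geq 1$ and $\varepsilon>0$. If the genus of simple cubic graphs has an $\alpha$-approximation, then \uncut{} has a $(1+\varepsilon)\alpha$-approximation. Hence, unless $\mathrm{P}=\mathrm{NP}$, the genus has no constant-factor approximation, even on cubic graphs.
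\end{theorem}

\begin{theorem}\label{thm:cr}
Let $\alpha\geq 1$ and $\varepsilon>0$. If the crossing number of simple graphs has an $\alpha$-approximation, then \uncut{} has a $(1+\varepsilon)\alpha$-approximation. Hence, unless $\mathrm{P}=\mathrm{NP}$, the crossing number has no constant-factor approximation. The same holds for the pair, odd, and independent odd crossing numbers.
\end{theorem}

The preprint~\cite{OAI26} is used only for the sentences beginning with ``Hence''. Without it, the same conclusions follow under the Unique Games Conjecture from~\cite{KKMO07}.

For the local crossing number the method gives much more, because there the sandwich problem is hard already as a question of feasibility.

\begin{theorem}\label{thm:lcr}
For every $\varepsilon>0$ it is NP-hard to distinguish, given a simple graph $G$ on $N$ vertices, between $\lcr(G)\leq 1$ and $\lcr(G)>N^{1/3-\varepsilon}$.
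\end{theorem}

In particular, unless $\mathrm{P}=\mathrm{NP}$, the local crossing number has no $f(\OPT)$-approximation for any function $f$.

\paragraph*{Our techniques.}
For the genus, the quarantine prescribes the cyclic order of the edges at each vertex up to reversal. This leaves one binary choice per vertex. We represent an edge of the \uncut{} instance by a ribbon of $2W+1$ parallel edges. Two ribbons can pass each other on a single handle, but a twisted ribbon needs about $W$ handles. The genus therefore counts twisted ribbons, which correspond to uncut edges. To lift the quarantine we replace each vertex by many disjoint $3$-connected planar graphs, one of which has to be embedded in the planar way.

For the crossing number, a cycle that is expensive to cross splits the plane into two sides. Each vertex of the \uncut{} instance chooses a side, and an uncut edge has to cross the cycle.

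For the local crossing number we replace edges by bundles of paths and control both the width and the length of each bundle. Two bundles can cross if each is long enough to absorb the width of the other. With two parameters one can create a cyclic pattern of permissions, and this pattern expresses a not-all-equal constraint.

Several ingredients come from earlier work. The term \emph{quarantine} is due to Cai and Cai~\cite{CC15}. That one-sided curves force large orientable genus was shown for projective graphs by Fiedler, Huneke, Richter and Robertson~\cite{FHRR95}. Grochow and Tucker-Foltz~\cite{GT18} encoded unique games in the homology of surfaces, though not in the genus of a graph. Grids that fix a rotation appear in~\cite{PSS11}. Bundles of parallel paths are a standard way to make an edge hard to cross~\cite{GJ83,UW21}, and Cabello~\cite{Cab13} draws a light graph on a heavy frame in order to encode multiway cut. Our sandwich problem for drawings is a special case of Kratochv\'il's weak realizability~\cite{Kra91}. Ordering constraints on parallel paths also underlie hardness proofs for simultaneous embedding~\cite{ADN15}.

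\paragraph*{Outline.}
Section~\ref{sec:prelim} fixes notation and states the results we cite. Sections~\ref{sec:genus}, \ref{sec:cr} and~\ref{sec:lcr} prove Theorems~\ref{thm:genus}, \ref{thm:cr} and~\ref{thm:lcr}, respectively. Section~\ref{sec:conc} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Embeddings}

Let $G$ be a connected loopless multigraph with at least one edge. A \emph{rotation system} $\rho$ assigns to each vertex a cyclic order of its incident edges. A \emph{corner} at $v$ is an edge together with its successor in the rotation at $v$. The \emph{faces} of $\rho$ are the closed walks that, on entering a vertex along an edge, leave it along the successor of that edge. Every corner belongs to exactly one face. If there are $f$ faces, the genus $g(\rho)$ is defined by
\[
|V(G)|-|E(G)|+f=2-2g(\rho).
\]
Rotation systems describe the cellular embeddings in orientable surfaces, and $\gamma(G)=\min_\rho g(\rho)$.

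A subgraph inherits a rotation system by restriction. Contracting an edge $e$ whose ends have rotations $(e,a_1,\dots,a_p)$ and $(e,b_1,\dots,b_q)$ produces the rotation $(a_1,\dots,a_p,b_1,\dots,b_q)$. We use three standard facts; see~\cite{MT01}.
\begin{itemize}
\item[(E1)] Passing to a connected subgraph, or contracting an edge that is not a loop, does not increase the genus of the rotation system.
\item[(E2)] If $G_1,\dots,G_r$ are vertex-disjoint connected subgraphs of $G$, then the genera of their inherited rotation systems sum to at most $g(\rho)$.
\item[(E3)] (Whitney) A subdivision of a $3$-connected planar graph has exactly two rotation systems of genus $0$, and one is the reversal of the other.
\end{itemize}

\subsection{Drawings}

In a \emph{drawing}, vertices are distinct points of the sphere and edges are simple arcs that pass through no vertex other than their ends. Apart from common ends, two edges meet in finitely many points. Each such point is a transversal crossing and lies on no third edge. Two edges are \emph{independent} if they have no common end.

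The \emph{independent odd crossing number} is the minimum, over all drawings, of the number of pairs of independent edges that cross an odd number of times. The \emph{odd crossing number} counts all pairs that cross an odd number of times, and the \emph{pair crossing number} counts all pairs that cross. The following two facts hold also for curves that cross themselves.
\begin{itemize}
\item[(D1)] Given a closed curve $Z$ in general position, the points outside $Z$ can be colored with $\pm1$ so that a curve crosses $Z$ an odd number of times exactly when its ends have different colors.
\item[(D2)] (van Kampen~\cite{vK32}) In every drawing of $K_{3,3}$, the total number of crossings between independent edges is odd.
\end{itemize}

\subsection{Problems and approximation algorithms}

An \emph{$\alpha$-approximation} is a polynomial-time algorithm that returns a solution of cost at most $\alpha\cdot\OPT$. Here a solution is a rotation system, a drawing given by its planarization, or a bipartition. Our reductions also relate the optimum values, so they apply equally to algorithms that only estimate $\OPT$.

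For a graph $Q$ and $x\colon V(Q)\to\{\pm1\}$, let $\unc(x)$ be the number of \emph{uncut} edges, that is, edges $uv$ with $x_u=x_v$. \uncut{} asks to minimize $\unc(x)$, and we write $\beta(Q)$ for the minimum. Components can be treated separately and bipartite graphs are solved exactly. We may therefore assume that $Q$ is connected and $\beta(Q)\geq1$.

\begin{theorem}[\cite{OAI26}]\label{thm:uncut}
For every fixed $C>1$, approximating \uncut{} within factor $C$ is NP-hard, even on simple undirected unweighted graphs.
\end{theorem}

An instance of \textsc{Monotone NAE-3SAT} is a set of clauses, each consisting of three distinct variables. The question is whether some truth assignment gives every clause both a true and a false variable. This is $2$-coloring of $3$-uniform hypergraphs, which is NP-complete~\cite{Lov73}.

\section{Hardness for genus}\label{sec:genus}

An instance of \textsc{Quarantined Genus} is a connected loopless multigraph $H$ of minimum degree at least $3$, together with a rotation system $\rho$. For $x\colon V(H)\to\{\pm1\}$, let $\rho^x$ be obtained from $\rho$ by reversing the rotation at every vertex $v$ with $x_v=-1$. The goal is to minimize $g(\rho^x)$.

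\subsection{From \uncut{} to \textsc{Quarantined Genus}}

\begin{lemma}\label{lem:ribbons}
Let $Q$ be a connected simple graph with $m\geq1$ edges, and let $W$ be a positive integer. One can construct, in time polynomial in $m$ and $W$, an instance $(H,\rho)$ of \textsc{Quarantined Genus} with $V(H)=V(Q)$ such that
\[
\bigl|\,g(\rho^x)-W\cdot\unc(x)\,\bigr|\leq m\qquad\text{for every }x\colon V(Q)\to\{\pm1\}.
\]
\end{lemma}

\begin{proof}
Replace each edge $e$ of $Q$ by a \emph{ribbon} of parallel edges $e_0,e_1,\dots,e_{2W}$. The rotation $\rho$ at a vertex lists the incident ribbons one after another, in any order, and lists each ribbon by increasing index. All degrees are at least $2W+1\geq3$.

Fix $x$. Call a corner of $\rho^x$ \emph{inner} if it consists of two edges of one ribbon whose indices differ by $1$, and \emph{outer} otherwise. A vertex $v$ has one outer corner for each incident ribbon, so there are $2m$ outer corners in total. Call a face \emph{inner} if all its corners are inner. An inner face stays within one ribbon.

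\begin{claim}\label{cl:faces}
The ribbon of an edge $uv$ contains $2W$ inner faces if $x_u\neq x_v$, and none if $x_u=x_v$.
\end{claim}

\begin{proof}
An inner face of this ribbon visits $u$ and $v$ alternately. Passing through $u$ changes the index of the current edge by $x_u$, and passing through $v$ changes it by $x_v$. If $x_u=x_v$, then the index is strictly monotone along the walk, so the walk cannot close. If $x_u\neq x_v$, then $e_i$ and $e_{i+1}$ bound a face of length $2$ for each $0\leq i<2W$. These faces use all the inner corners of the ribbon.
\end{proof}

Let $f'$ be the number of faces that are not inner. Each of them contains an outer corner, so $1\leq f'\leq 2m$. By Claim~\ref{cl:faces}, there are $2W(m-\unc(x))+f'$ faces in total. With $n=|V(Q)|$, Euler's formula gives
\begin{align*}
2g(\rho^x)&=2-n+(2W+1)m-2W(m-\unc(x))-f'\\
&=2W\cdot\unc(x)+(m-n+2-f').
\end{align*}
Since $2\leq n\leq m+1$, the last bracket lies between $-2m$ and $m$. The lemma follows.
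\end{proof}

\subsection{Lifting the quarantine}

The next reduction preserves the optimum exactly.

\begin{lemma}\label{lem:lift}
Given an instance $(H,\rho)$ of \textsc{Quarantined Genus}, one can construct in polynomial time a connected simple cubic graph $G$ such that:
\begin{itemize}
\item $\gamma(G)\leq g(\rho^x)$ for every $x$;
\item from any rotation system $\sigma$ of $G$ one can compute in polynomial time an $x$ with $g(\rho^x)\leq g(\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L=|E(H)|$. Euler's formula gives $g(\rho^x)\leq L/2<L$ for every $x$.

Consider a vertex $v$ of $H$ with rotation $(e_1,\dots,e_d)$, where $d\geq3$. Its gadget $G^v$ consists of $2L$ disjoint cycles, called \emph{rings}:
\[
C_1=b_{1,1}\,b_{1,2}\cdots b_{1,d},\qquad
C_i=a_{i,1}\,b_{i,1}\,a_{i,2}\,b_{i,2}\cdots a_{i,d}\,b_{i,d}\quad(2\leq i\leq 2L),
\]
together with the \emph{spokes} $b_{i,j}a_{i+1,j}$ for $1\leq i<2L$ and $1\leq j\leq d$. The vertex $b_{2L,j}$ is the \emph{port} of $e_j$. To obtain $G$, take the disjoint union of the gadgets and, for each edge of $H$, join its two ports. Every vertex lies on two ring edges and on one further edge, so $G$ is cubic. It is also simple and connected, and it has at most $8L^2$ vertices.

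\begin{claim}\label{cl:genus-there}
For every $x$ we have $\gamma(G)\leq g(\rho^x)$.
\end{claim}

\begin{proof}
Drawing the rings as concentric circles embeds $G^v$ in a disc, with the ports on the boundary in the order $1,\dots,d$. The mirror image has the opposite order. Take the embedding of $H$ described by $\rho^x$, and replace a small disc around each vertex $v$ by the appropriate one of these two drawings. This embeds $G$ in the same surface.
\end{proof}

\begin{claim}\label{cl:genus-back}
From a rotation system $\sigma$ of $G$ one can compute an $x$ with $g(\rho^x)\leq g(\sigma)$.
\end{claim}

\begin{proof}
If $g(\sigma)\geq L$, then any $x$ will do, so assume $g(\sigma)<L$. Fix a vertex $v$ of $H$. For $i=1,\dots,L$, let $K_i$ be the subgraph of $G^v$ formed by $C_{2i-1}$, $C_{2i}$ and the spokes between them. These $L$ subgraphs are vertex-disjoint. By (E2), one of them inherits from $\sigma$ a rotation system of genus $0$, and we find it by counting faces. Let it be $K_i$, and put $h=2i-1$.

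The graph $K_i$ is a subdivision of the prism over a $d$-cycle, which is planar and $3$-connected. By (E3), its rotation system is that of the concentric drawing or of its mirror image. Traverse $C_h$ in the direction of increasing $j$. Then either the rotation at $b_{h,j}$ is
\[
(\text{previous edge of }C_h,\ \text{spoke},\ \text{next edge of }C_h)
\]
for every $j$, or it is the reverse of this for every $j$. Set $x_v=+1$ in the first case and $x_v=-1$ in the second.

Let $T_v$ be the union of the path $b_{h,1},\dots,b_{h,2},\dots,b_{h,d}$ along $C_h$ and the $d$ disjoint paths
\[
b_{h,j},\ a_{h+1,j},\ b_{h+1,j},\ a_{h+2,j},\ \dots,\ a_{2L,j},\ b_{2L,j}\qquad(1\leq j\leq d).
\]
Then $T_v$ is a tree containing all the ports of $G^v$. Delete the rest of $G^v$ and contract $T_v$ to a single vertex. By the contraction rule, the rotation at this vertex is $(e_1,\dots,e_d)$ if $x_v=+1$, and its reverse if $x_v=-1$.

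Doing this for every $v$ turns $G$ into $H$ and $\sigma$ into $\rho^x$. By (E1), $g(\rho^x)\leq g(\sigma)$.
\end{proof}

Claims~\ref{cl:genus-there} and~\ref{cl:genus-back} are the two assertions of the lemma.
\end{proof}

We can now prove Theorem~\ref{thm:genus}. Let $Q$ be a connected instance of \uncut{} with $m$ edges and $\beta=\beta(Q)\geq1$. Apply Lemma~\ref{lem:ribbons} with $W=\lceil 2m/\varepsilon\rceil$, and then Lemma~\ref{lem:lift}. The resulting cubic graph satisfies $|\gamma(G)-W\beta|\leq m$. An $\alpha$-approximation returns a rotation system $\sigma$ with $g(\sigma)\leq\alpha(W\beta+m)$. From it we compute $x$ with $W\cdot\unc(x)-m\leq g(\rho^x)\leq g(\sigma)$. Therefore
\[
\unc(x)\leq\alpha\beta+\frac{(\alpha+1)m}{W}\leq\alpha\beta+\varepsilon\alpha\leq(1+\varepsilon)\alpha\beta .
\]
The second sentence of Theorem~\ref{thm:genus} now follows from Theorem~\ref{thm:uncut}.

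\section{Hardness for crossing number}\label{sec:cr}

Here the prohibition is that the edges of a certain frame must not cross each other. We build the frame and enforce the prohibition in a single lemma.

\begin{lemma}\label{lem:cr}
Let $Q$ be a connected simple graph with $m\geq1$ edges, and let $W\geq m$ be an integer. One can construct, in time polynomial in $W$, a simple graph $G$ such that:
\begin{itemize}
\item $\cro(G)\leq W\beta(Q)+m^2$;
\item from any drawing of $G$ in which $X$ pairs of independent edges cross an odd number of times, one can compute in polynomial time an $x$ with $\unc(x)\leq X/W$.
\end{itemize}
\end{lemma}

\begin{proof}
We first define a graph $S$. Start with a cycle $Z$ that has four consecutive vertices $a_v,b_v,c_v,d_v$ for every $v\in V(Q)$, and no other vertices. For every $v$ add two vertices $t_v,f_v$ and the paths $a_vt_vc_v$ and $b_vf_vd_v$. All edges introduced so far are \emph{heavy}. Orient the edges of $Q$ arbitrarily, and for every edge from $u$ to $v$ add the \emph{light} edge $t_uf_v$. The graph $G$ is obtained from $S$ by replacing each heavy edge with a \emph{bundle} of $W$ internally disjoint paths of length $2$.

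\begin{claim}\label{cl:cr-there}
For every $x$ we have $\cro(G)\leq W\cdot\unc(x)+m^2$.
\end{claim}

\begin{proof}
Draw $Z$ as a circle and name its sides $+1$ and $-1$. Draw $a_vt_vc_v$ close to $Z$ on side $x_v$, and $b_vf_vd_v$ close to $Z$ on side $-x_v$. The heavy edges do not cross. Each side now has a \emph{main face}, a disc whose boundary contains all the vertices $t_v$ and $f_v$ of that side. An edge of $Z$ that joins two different quadruples borders both main faces.

If $x_u\neq x_v$, then $t_u$ and $f_v$ lie on the same main face, and we draw the light edge as a chord of that face. If $x_u=x_v$, we draw it as two chords, one in each main face, so that it crosses $Z$ once. The chords can be drawn so that any two cross at most once. Hence the light edges cross each other at most $2\binom m2\leq m^2$ times.

Finally, draw each bundle in a thin strip along its heavy edge. Each of the $\unc(x)$ crossings with $Z$ turns into $W$ crossings.
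\end{proof}

\begin{claim}\label{cl:cr-back}
From a drawing of $G$ in which $X$ pairs of independent edges cross an odd number of times, one can compute an $x$ with $\unc(x)\leq X/W$.
\end{claim}

\begin{proof}
Call these $X$ pairs \emph{odd}. Choose one path from each bundle, uniformly and independently. Let $Y_1$ be the number of odd pairs in which both edges lie on chosen paths. Let $Y_2$ be the number of odd pairs consisting of a light edge and an edge of a chosen path.

The two edges of one path are not independent. So an odd pair of bundle edges is counted in $Y_1$ with probability at most $1/W^2$. An odd pair of a light edge and a bundle edge is counted in $Y_2$ with probability $1/W$. Since $m\leq W$, we get $\mathbb{E}[mY_1+Y_2]\leq X/W$. By the method of conditional expectations we find a choice with
\[
mY_1+Y_2\leq X/W.
\]
If $Y_1\geq1$, then every $x$ satisfies $\unc(x)\leq m\leq X/W$. So assume $Y_1=0$.

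The chosen paths and the light edges form a drawing of $S$, in which an edge may cross itself. Since $Y_1=0$, any two independent heavy edges cross an even number of times. Let $\chi$ be the coloring given by (D1) for the closed curve $Z$, and put $x_v=\chi(t_v)$.

We show that $\chi(f_v)=-x_v$. Join $t_v$ to $f_v$ by an auxiliary curve in general position. Together with $Z$ and the paths $a_vt_vc_v$ and $b_vf_vd_v$, it forms a drawing of $K_{3,3}$ with parts $\{a_v,c_v,f_v\}$ and $\{b_v,d_v,t_v\}$. The edge $d_va_v$ of this $K_{3,3}$ is the long arc of $Z$. Two independent edges of the $K_{3,3}$, neither of which is the auxiliary curve, are vertex-disjoint paths of heavy edges, so they cross an even number of times. The edges independent of the auxiliary curve are the four arcs that make up $Z$. By (D2), the auxiliary curve crosses $Z$ an odd number of times, and so $\chi(f_v)\neq\chi(t_v)$.

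Now let $t_uf_v$ be the light edge of an uncut edge of $Q$. Then $\chi(t_u)=x_u=x_v\neq\chi(f_v)$, so this light edge crosses $Z$ an odd number of times. It therefore crosses some edge of a chosen path on $Z$ an odd number of times. The two edges are independent, because $t_u$ and $f_v$ do not lie on $Z$. Thus every uncut edge contributes its own pair to $Y_2$, and $\unc(x)\leq Y_2\leq X/W$.
\end{proof}

Claim~\ref{cl:cr-there} for an optimal $x$ and Claim~\ref{cl:cr-back} prove the lemma.
\end{proof}

To deduce Theorem~\ref{thm:cr}, assume $\varepsilon\leq1$ and apply Lemma~\ref{lem:cr} with $W=\lceil m^2/\varepsilon\rceil$. For each of the four crossing numbers in the theorem, the cost of a drawing is at least its number $X$ of odd independent pairs and at most its number of crossings. The optimum therefore lies between $W\beta$ and $W\beta+m^2$, where $\beta=\beta(Q)\geq1$. An $\alpha$-approximation returns a drawing with $X\leq\alpha(W\beta+m^2)$, from which we compute $x$ with
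\[
\unc(x)\leq\alpha\beta+\alpha m^2/W\leq(1+\varepsilon)\alpha\beta .
\]
Theorem~\ref{thm:uncut} completes the proof.

\section{Hardness for local crossing number}\label{sec:lcr}

A \emph{typed graph} is a simple graph $S$ in which every edge $e$ has a \emph{type} $(w(e),\ell(e))$. The type is a pair of non-negative integers with $w(e)+\ell(e)\leq3$, which will be the exponents of the width and the length of a bundle. Two distinct edges $e,f$ are \emph{compatible} if
\[
w(e)\leq\ell(f)\quad\text{and}\quad w(f)\leq\ell(e).
\]
A drawing is \emph{legal} if only compatible edges cross. \textsc{Sandwich Drawing} asks whether a typed graph has a legal drawing. The number of crossings is not restricted.

\subsection{The sandwich problem}

\begin{lemma}\label{lem:sandwich}
Given an instance $\varphi$ of \textsc{Monotone NAE-3SAT} with $m\geq1$ clauses, one can construct in polynomial time a typed graph $S$, with $15m$ edges and no isolated vertices, such that:
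\begin{itemize}
\item if $\varphi$ is satisfiable, then $S$ has a legal drawing with at most $3m$ crossings on each edge;
\item if $S$ has a legal drawing, then $\varphi$ is satisfiable.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that every variable occurs in some clause. The \emph{frame} is a cycle $Z$ with three consecutive vertices $p_c,r_c,q_c$ for every clause $c$, and no other vertices. For every variable $y$ we add a vertex $u_y$. For every clause $c=\{y_1,y_2,y_3\}$ and every $i\in\{1,2,3\}$ we add a vertex $z_{c,i}$ with four incident edges:
\begin{itemize}
\item the edges $p_cz_{c,i}$ and $z_{c,i}q_c$, which form \emph{wall $i$} of $c$;
\item the edge $z_{c,i}r_c$, which is \emph{tether $i$} of $c$;
\item the \emph{link} $z_{c,i}u_{y_i}$.
\end{itemize}
Frame edges have type $(3,0)$ and links have type $(0,2)$. The remaining types are as follows.
\[
\begin{array}{l|ccc}
 & i=1 & i=2 & i=3\\ \hline
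\text{edges of wall }i & (2,1) & (1,0) & (0,0)\\
\text{tether }i & (0,0) & (1,2) & (0,1)
\end{array}
\]
Taking indices modulo $3$, one reads off five properties.
\begin{itemize}
\item[(a)] A frame edge is compatible with no edge.
\item[(b)] Edges of walls with different indices are incompatible.
\item[(c)] Tether $i$ is incompatible with the edges of wall $i+1$.
\item[(d)] Tether $i+1$ is compatible with the edges of wall $i$.
\item[(e)] A link is compatible with every edge outside the frame.
\end{itemize}
Informally, if walls $i$ and $i+1$ lie on the same side of the frame, then wall $i$ must be the one nearer to $r_c$. Any two of the three walls can comply with this, but all three cannot.

\begin{claim}\label{cl:sw-there}
If $\varphi$ is satisfiable, then $S$ has a legal drawing with at most $3m$ crossings on each edge.
\end{claim}

\begin{proof}
Draw $Z$ as a circle and name its sides true and false. We put $u_y$ and all its neighbors on the side given by the value of $y$ in a satisfying assignment. For each clause $c$, each side receives one or two of the vertices $z_{c,i}$.

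If a side receives one of them, draw its wall and tether close to the arc $p_cr_cq_c$, without crossings. If it receives two, their indices are $i$ and $i+1$ for some $i$. Draw wall $i$ and tether $i$ as before, and draw wall $i+1$ just beyond wall $i$. Let tether $i+1$ cross the edge $p_cz_{c,i}$ once and continue to $r_c$ inside the triangle $p_cz_{c,i}r_c$. This is allowed by (d). Let the link of $z_{c,i}$ start by crossing the edge $z_{c,i+1}q_c$, which is allowed by (e).

On each side, the region beyond all the walls is a disc, and every link of that side has reached its boundary. Place the vertices $u_y$ of that side in the disc and complete the links so that any two cross at most once. This is allowed by (e). Each wall edge and each tether is crossed at most once. Each link crosses at most one wall edge and at most $3m-1$ other links.
\end{proof}

\begin{claim}\label{cl:sw-back}
If $S$ has a legal drawing, then $\varphi$ is satisfiable.
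\end{claim}

\begin{proof}
By (a), the frame is drawn as a simple closed curve that nothing crosses. Assign to each variable $y$ the side that contains $u_y$. The links force $z_{c,i}$ to lie on the same side as $u_{y_i}$.

Suppose that all three variables of a clause $c$ receive the same value. Then the walls and tethers of $c$ lie in one closed disc $D$ bounded by $Z$. Let $P_i$ be the curve of wall $i$. It may cross itself, so let $P_i'\subseteq P_i$ be a simple arc from $p_c$ to $q_c$. By (b), the connected sets $P_i\setminus\{p_c,q_c\}$ are pairwise disjoint. Hence $P_1',P_2',P_3'$ are internally disjoint arcs across $D$ with the same ends, and they are linearly ordered by their position relative to $r_c$.

Let $P_i'$ be the last one as seen from $r_c$. Then $P_{i+1}'$ separates the interior of $P_i'$ from $r_c$ in $D$. The set $P_i\setminus\{p_c,q_c\}$ is connected and avoids $P_{i+1}'$, so $P_{i+1}'$ also separates $z_{c,i}$ from $r_c$. Thus tether $i$ crosses wall $i+1$, contradicting (c).
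\end{proof}

The lemma follows from Claims~\ref{cl:sw-there} and~\ref{cl:sw-back}.
\end{proof}

\subsection{From the sandwich problem to hardness of approximation}

\begin{lemma}\label{lem:gap}
Let $S$ be a typed graph with $M\geq2$ edges and no isolated vertices. Let $\lambda$ and $t$ be positive integers, and put $s=3\lambda M^2$. One can construct, in time polynomial in $s$ and $t$, a simple graph $G$ with at most $st^3$ vertices such that:
\begin{itemize}
\item if $S$ has a legal drawing with at most $\lambda$ crossings on each edge, then $\lcr(G)\leq1$;
\item if $\lcr(G)\leq t/s$, then $S$ has a legal drawing.
\end{itemize}
\end{lemma}

\begin{proof}
Replace each edge $e$ of $S$ by a bundle of $t^{w(e)}$ internally disjoint paths, each with $\lambda t^{\ell(e)}+2$ edges. Since $w(e)+\ell(e)\leq3$, the resulting graph $G$ has at most $2M+2\lambda Mt^3\leq st^3$ vertices.

\begin{claim}\label{cl:gap-there}
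If $S$ has a legal drawing with at most $\lambda$ crossings on each edge, then $\lcr(G)\leq1$.
\end{claim}

\begin{proof}
Draw the paths of each bundle side by side in a thin strip along the corresponding edge. A crossing of $e$ with $f$ produces $t^{w(f)}$ crossings on each path of the bundle of $e$. The two edges are compatible, so $t^{w(f)}\leq t^{\ell(e)}$. Hence each path of this bundle carries at most $\lambda t^{\ell(e)}$ crossings. Place its internal vertices so that its first and last edges are uncrossed and every other edge is crossed at most once.
\end{proof}

\begin{claim}\label{cl:gap-back}
If $\lcr(G)\leq t/s$, then $S$ has a legal drawing.
\end{claim}

\begin{proof}
Take a drawing of $G$ with at most $t/s$ crossings on each edge. Choose one path from each bundle, uniformly and independently. Consider two incompatible edges of $S$, and name them $e,f$ so that $w(f)\geq\ell(e)+1$.

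Condition on the path chosen for $e$. It has at most $3\lambda t^{\ell(e)}$ edges, so it crosses at most $3\lambda t^{\ell(e)+1}/s$ paths of the bundle of $f$. That bundle has at least $t^{\ell(e)+1}$ paths. So the two chosen paths cross with probability at most $3\lambda/s=1/M^2$.

There are fewer than $M^2$ incompatible pairs. Hence, for some choice, no incompatible pair of chosen paths crosses. Removing loops from the chosen paths turns them into simple arcs and creates no new crossings. These arcs form a legal drawing of $S$.
\end{proof}

Claims~\ref{cl:gap-there} and~\ref{cl:gap-back} prove the lemma.
\end{proof}

It remains to compose the two reductions. Given $\varepsilon>0$, fix an integer $j\geq2$ with $(j-1)/(3j+1)\geq1/3-\varepsilon$. Apply Lemma~\ref{lem:sandwich} to a formula $\varphi$ with $m$ clauses. Then apply Lemma~\ref{lem:gap} with $M=15m$, $\lambda=3m$ and $t=s^j$. This takes polynomial time and gives a graph $G$ on $N\leq s^{3j+1}$ vertices. If $\varphi$ is satisfiable, then $\lcr(G)\leq1$. Otherwise
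\[
\lcr(G)>t/s=s^{j-1}\geq N^{(j-1)/(3j+1)}\geq N^{1/3-\varepsilon}.
\]
This proves Theorem~\ref{thm:lcr}.

\section{Conclusions}\label{sec:conc}

We have shown that the orientable genus and the crossing number are at least as hard to approximate as \uncut, and that the local crossing number is NP-hard to approximate within a polynomial factor. Three natural questions are not answered by our reductions.

The first is whether the Euler genus has a constant-factor approximation. The graph $G$ built in Section~\ref{sec:genus} embeds in a non-orientable surface of Euler genus at most $m$, because each ribbon can be laid flat on a twisted band. Its hardness comes entirely from the requirement of orientability.

The second is whether the crossing number has a constant-factor approximation on graphs of bounded degree. In Lemma~\ref{lem:cr}, the vertices of high degree are what allows each part of the frame to choose its side at no cost.

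The third is the right exponent in Theorem~\ref{thm:lcr}. The value $1/3$ comes from the condition $w(e)+\ell(e)\leq3$. A version of Lemma~\ref{lem:sandwich} that uses only types with $w(e)+\ell(e)\leq2$ would raise it to $1/2$.

\begin{thebibliography}{99}
\small

\bibitem{ADN15} P.~Angelini, G.~Da Lozzo, and D.~Neuwirth. Advancements on SEFE and partitioned book embedding problems. \emph{Theoret. Comput. Sci.} 575, 2015.

\bibitem{BCKP16} I.~Bliznets, M.~Cygan, P.~Komosa, and M.~Pilipczuk. Hardness of approximation for $H$-free edge modification problems. arXiv:1606.02688, 2016.

\bibitem{Cab13} S.~Cabello. Hardness of approximation for crossing number. \emph{Discrete Comput. Geom.} 49, 2013.

\bibitem{CC15} L.~Cai and Y.~Cai. Incompressibility of $H$-free edge modification problems. \emph{Algorithmica} 71, 2015.

\bibitem{CS18} C.~Chekuri and A.~Sidiropoulos. Approximation algorithms for Euler genus and related problems. \emph{SIAM J. Comput.} 47, 2018.

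\bibitem{CKK97} J.~Chen, S.~P. Kanchi, and A.~Kanevsky. A note on approximating graph genus. \emph{Inform. Process. Lett.} 61, 1997.

\bibitem{CT22} J.~Chuzhoy and Z.~Tan. A subpolynomial approximation algorithm for graph crossing number in low-degree graphs. In \emph{STOC}, 2022.

\bibitem{FHRR95} J.~R. Fiedler, J.~P. Huneke, R.~B. Richter, and N.~Robertson. Computing the orientable genus of projective graphs. \emph{J. Graph Theory} 20, 1995.

\bibitem{GJ83} M.~R. Garey and D.~S. Johnson. Crossing number is NP-complete. \emph{SIAM J. Algebraic Discrete Methods} 4, 1983.

\bibitem{GKO25} T.~Gima, Y.~Kobayashi, and Y.~Okada. Structural parameterizations of $k$-planarity. In \emph{Graph Drawing}, 2025.

\bibitem{GB07} A.~Grigoriev and H.~L. Bodlaender. Algorithms for graphs embeddable with few crossings per edge. \emph{Algorithmica} 49, 2007.

\bibitem{GT18} J.~A. Grochow and J.~Tucker-Foltz. Computational topology and the Unique Games Conjecture. In \emph{SoCG}, 2018.

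\bibitem{JM18} Y.~Jing and B.~Mohar. Efficient polynomial-time approximation scheme for the genus of dense graphs. In \emph{FOCS}, 2018.

\bibitem{vK32} E.~R. van Kampen. Komplexe in euklidischen R\"aumen. \emph{Abh. Math. Sem. Univ. Hamburg} 9, 1933.

\bibitem{KS15} K.~Kawarabayashi and A.~Sidiropoulos. Beyond the Euler characteristic: approximating the genus of general graphs. In \emph{STOC}, 2015.

\bibitem{KS19} K.~Kawarabayashi and A.~Sidiropoulos. Polylogarithmic approximation for Euler genus on bounded degree graphs. In \emph{STOC}, 2019.

\bibitem{KKMO07} S.~Khot, G.~Kindler, E.~Mossel, and R.~O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \emph{SIAM J. Comput.} 37, 2007.

\bibitem{KM13} V.~P. Korzhik and B.~Mohar. Minimal obstructions for 1-immersions and hardness of 1-planarity testing. \emph{J. Graph Theory} 72, 2013.

\bibitem{Kra91} J.~Kratochv\'il. String graphs II: Recognizing string graphs is NP-hard. \emph{J. Combin. Theory Ser. B} 52, 1991.

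\bibitem{Lov73} L.~Lov\'asz. Coverings and colorings of hypergraphs. In \emph{Proc. 4th Southeastern Conference on Combinatorics, Graph Theory and Computing}, 1973.

\bibitem{MT01} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem{OAI26} OpenAI. Constant-factor hardness of Min-UnCut. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{PSS11} M.~J. Pelsmajer, M.~Schaefer, and D.~\v{S}tefankovi\v{c}. Crossing numbers of graphs with rotation systems. \emph{Algorithmica} 60, 2011.

\bibitem{RST12} P.~Raghavendra, D.~Steurer, and M.~Tulsiani. Reductions between expansion problems. In \emph{CCC}, 2012.

\bibitem{Tho89} C.~Thomassen. The graph genus problem is NP-complete. \emph{J. Algorithms} 10, 1989.

\bibitem{Tho97} C.~Thomassen. The genus problem for cubic graphs. \emph{J. Combin. Theory Ser. B} 69, 1997.

\bibitem{UW21} J.~C. Urschel and J.~Wellens. Testing gap $k$-planarity is NP-complete. \emph{Inform. Process. Lett.} 169, 2021.

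\end{thebibliography}

\end{document}
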